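\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\bp}{\mathbf{p}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Diff}{Diff}

\begin{document}
\title{The Secondary Stable Homology of Moduli Spaces of Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Galatius, Kupers, and Randal-Williams showed that the failure of Harer stability is itself stable in a range. We compute its stable value with rational coefficients. The answer lies in even degrees and is counted by partitions with no part congruent to $2$ modulo $3$. We also prove secondary homological stability for closed surfaces, where there is no stabilization map. It follows that the rational cohomology of $\M_g$ is tautological in degrees at most $4g/5-1$, and that the Faber--Zagier relations are a basis for all tautological relations in codimension at most $2g/5$. The main step compares two descriptions of the homology of the universal Jacobian, one from unordered configuration spaces and one from the Madsen--Weiss theorem.
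\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The mapping class group of a compact connected oriented surface $\Sigma_{g,b}$ of genus $g$ with $b$ boundary components is
\[
\Gamma_{g,b}:=\pi_0\Diff^+_\partial(\Sigma_{g,b}).
\]
For $g\geq 2$, the group $\Gamma_g:=\Gamma_{g,0}$ has the same rational homology as the moduli space $\M_g$ of smooth curves. In this paper, we determine this homology in a range of slope $4/5$, beyond the stable range of slope $2/3$. Coefficients are rational unless we say otherwise.

\subsection{Homological Stability}
Boundary connected sum gives homomorphisms $\Gamma_{g,1}\times\Gamma_{g',1}\to\Gamma_{g+g',1}$, which make $\bigoplus_g H_*(\Gamma_{g,1})$ into a ring. Multiplication by the class of a point $\sigma\in H_0(\Gamma_{1,1})$ is the \emph{stabilization map}. Harer \cite{Har} proved that it is an isomorphism when the genus is large compared to the degree. After improvements in \cite{Iva,Bol,RW16,GKRW}, it is known that $H_d(\Gamma_{g,1},\Gamma_{g-1,1})=0$ for $3d<2g$.

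Madsen and Weiss \cite{MW} computed the stable homology. Let $\Omega:=\Omega^\infty_0MTSO(2)$. The Pontryagin--Thom construction gives maps $B\Gamma_{g,b}\to\Omega$ which are isomorphisms on homology in the stable range, and
\[
H^*(\Omega)=\Q[\kappa_1,\kappa_2,\ldots],\qquad \kappa_i\in H^{2i}(\Omega).
\]

\subsection{Secondary Homological Stability}
Let $\lambda$ be a generator of $H_2(\Gamma_{3,1})\cong\Q$; it pairs nontrivially with $\kappa_1$. Galatius, Kupers, and Randal-Williams \cite{GKRW} proved that
\[
\lambda\colon H_d(\Gamma_{g,1},\Gamma_{g-1,1})\to H_{d+2}(\Gamma_{g+3,1},\Gamma_{g+2,1})
\]
is an isomorphism for $5d\leq 4g-4$. This is called \emph{secondary homological stability}. The map preserves the number $s=3d-2g$, and we call its colimit $K_s$ the \emph{secondary stable homology}. Their results give $K_0=\Q$ and $K_1=0$. To our knowledge, none of the groups $K_s$ with $s\geq2$ had been computed. Our first theorem computes all of them.

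Let $q(m)$ be the number of partitions of $m$ with no part congruent to $2$ modulo $3$, with $q(m)=0$ for $m<0$.

\begin{theorem}\label{thm:open}
The group $K_s$ vanishes for odd $s$, and $\dim K_{2m}=q(m)$. Therefore, if $5d\leq 4g-4$, then
\[
\dim H_d(\Gamma_{g,1},\Gamma_{g-1,1})=
\begin{cases}
q(3k-g)&\text{if } d=2k,\\
0&\text{if $d$ is odd.}
\end{cases}
\]
\end{theorem}

\subsection{Secondary Homological Stability for Closed Surfaces}
There is no stabilization map $\Gamma_g\to\Gamma_{g+1}$, so the relative groups above have no direct analogue for closed surfaces. Himes \cite{Him} met the same problem for configuration spaces of closed manifolds and solved it by constructing stabilization maps on chains. We instead take homology relative to $\Omega$, and we compare consecutive genera through the two maps
\[
B\Gamma_g\xleftarrow{\ c\ }B\Gamma_{g,1}\xrightarrow{\ h\ }B\Gamma_{g+1}
\]
which close the boundary with a disk and with a one-holed torus. Let $P_g$ be the homotopy pushout of this diagram, and set
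\[
a(n):=q(n)+q(n-2)+q(n-4)+\cdots.
\]
The values for $n=0,1,2,\ldots$ are $1,1,2,3,5,6,10,13,\ldots$.

\begin{theorem}\label{thm:closed}
Suppose that $g\geq2$ and $5d\leq 4g$.
\begin{enumerate}
\item The group $H_d(\Omega,P_g)$ vanishes.
\item The group $H_d(\Omega,B\Gamma_g)$ vanishes if $d$ is odd, and it has dimension $a(3k-g-1)$ if $d=2k$. In particular, it is isomorphic to $H_{d+2}(\Omega,B\Gamma_{g+3})$.
\end{enumerate}
\end{theorem}

The number $a(3k-g-1)$ is familiar in algebraic geometry. Faber and Zagier wrote down exactly this many polynomials of codimension $k$ in the classes $\kappa_i$ (see Definition~\ref{def:FZ}), and Pandharipande and Pixton \cite{PP} proved that they vanish on $\M_g$. They account for all of the relative cohomology.

\begin{theorem}\label{thm:taut}
Suppose that $g\geq2$.
\begin{enumerate}
\item If $5(d+1)\leq 4g$, then $H^d(\M_g)$ is spanned by monomials in the classes $\kappa_i$. In particular, it vanishes if $d$ is odd.
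\item If $5k\leq 2g$, then the Faber--Zagier relations of codimension $k$ are a basis for the kernel of $H^{2k}(\Omega)\to H^{2k}(\M_g)$. They are also a basis for the relations of codimension $k$ among the classes $\kappa_i$ in the rational Chow ring.
\end{enumerate}
\end{theorem}

Pixton's conjecture predicts that the Faber--Zagier relations span all relations in every codimension \cite{Pix}. Faber's computations verify this for $g\leq 23$, and they suggested that the number of relations depends only on $3k-g$ in a range (see \cite{Fab,PP}). For general $g$, there are no relations when $3k\leq g$, and the first relation appears when $3k=g+1$ \cite{Mor03,Ion}. We know of no earlier proof of either part of Theorem~\ref{thm:taut} in a range of degrees of slope greater than $2/3$.

\subsection{Proof Sketch of the Computation of the Secondary Stable Homology}
In the stable range, adding a boundary component does not change homology. We first show that in the secondary stable range, adding a boundary component \emph{doubles} relative homology. The reason is that, after passing to a suitable homology theory, a boundary circle contributes a vector space which satisfies the Frobenius relation, and a calculation in genus at most three forces this vector space to have dimension two. This is modeled on the usual proof that topological field theories are finite dimensional. A state space of dimension two also underlies the derivation of the Faber--Zagier relations from $3$-spin structures in \cite{PPZ}.

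Next let $H:=H_1(\Sigma_{g,1})$ and consider the homology of the universal Jacobians,
\[
\bigoplus_{g,n}H_*(\Gamma_{g,1};\Lambda^nH).
\]
We kill $\sigma$, invert $\lambda$, and invert the fundamental class $\tau$ of the Jacobian of genus one. The result can be computed in two ways.

Suppose we invert $\lambda$ first. Symmetric products of a surface are stratified by unordered configuration spaces, so the doubling result expresses the answer in terms of the unknown groups $K_s$ and one family of variables for each multiplicity of a point.

Suppose we invert $\tau$ first. The duality between $\Lambda^nH$ and $\Lambda^{2g-n}H$ turns multiplication by $\tau$ into the \emph{ordinary} stabilization map. The answer is therefore a polynomial ring given by the twisted Madsen--Weiss theorem. Dividing one Poincar\'e series by the other gives Theorem~\ref{thm:open}.

To rule out differentials in the first computation, we use a family of differential operators. The use of Fourier duality on the Jacobian, together with operators of this kind, to study tautological classes is due to Polishchuk \cite{Pol} and, in families, to Yin \cite{Yin}. The view of secondary stable homology as a localization is developed in \cite{RW25}.

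\subsection{Outline}
In Section~\ref{sec:modules}, we construct the homology theory mentioned above. In Section~\ref{sec:boundary}, we prove the doubling result. In Section~\ref{sec:jacobian}, we study the universal Jacobian and prove Theorem~\ref{thm:open}. We show that the Faber--Zagier relations are linearly independent in Section~\ref{sec:FZ}, and we prove Theorems~\ref{thm:closed} and~\ref{thm:taut} in Section~\ref{sec:closed}.

\section{Modules over the $E_2$-Algebra of Mapping Class Groups}\label{sec:modules}

In this section, we extend secondary stability to surfaces with several boundary components. We then construct a homology theory which detects secondary stable homology and has a K\"unneth theorem.

\subsection{Surfaces with Several Boundary Components}
The chain complex $R:=\bigoplus_gC_*(B\Gamma_{g,1})$ is an $E_2$-algebra graded by genus. A \emph{module} is an object of the derived $\infty$-category of $\Z$-graded left $R$-modules. Since $R$ is an $E_2$-algebra, this category has a monoidal product $\otimes=\otimes_R$ which preserves colimits in each variable \cite{Lur}. We write $H_{g,d}(M)$ for the homology of $M$ in genus $g$ and degree $d$, and $M/\sigma$ for the mapping cone of $\sigma$ on $M$. Maps of modules are allowed to shift the bidegree.

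\begin{definition}
The \textbf{offset} of the bidegree $(g,d)$ is $3d-2g$. Let $K:=R[\lambda^{-1}]/\sigma$, and let $K_s(M)$ be the homology of $K\otimes M$ in offset $s$. Explicitly,
\[
K_{3d-2g}(M)=\colim_k H_{g+3k,d+2k}(M/\sigma).
\]
We say that $M$ is \textbf{bounded below} if $K_s(M)=0$ for $s\ll0$.
\end{definition}

Thus $K_s(R)=K_s$. The class $\sigma$ has offset $-2$, the class $\lambda$ has offset $0$, and suspension raises offset by $3$.

\begin{definition}
Let $F_n:=\bigoplus_gC_*(B\Gamma_{g,n+1})$. We label the boundary components $\partial_0,\ldots,\partial_n$ and let $R$ act at $\partial_0$, so that $F_0=R$. Gluing to the other boundary components defines maps of modules
\[
c\colon F_1\to F_0,\qquad h\colon F_1\to F_0,\qquad \Delta\colon F_1\to F_2,\qquad \beta\colon F_2\to F_0.
\]
Here $c$ attaches a disk, $h$ attaches a one-holed torus, $\Delta$ attaches a pair of pants, and $\beta$ joins $\partial_1$ to $\partial_2$ by a cylinder. The same operations can be applied to any of the components $\partial_1,\ldots,\partial_n$ in $F_n$.
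\end{definition}

The maps $c$ and $\Delta$ preserve offset, while $h$ and $\beta$ lower it by $2$.

Gluing at $\partial_0$ makes the collection of all $F_n$ an $E_2$-algebra in symmetric sequences. This gives associative products $F_m\otimes F_n\to F_{m+n}$. It also makes each $F_n$ an $E_2$-module over $R$, and hence an object of the Drinfeld center of the category of modules (see \cite{Fra}). That is, there are equivalences $F_n\otimes M\simeq M\otimes F_n$ which are natural and multiplicative in $M$. The products respect these equivalences. The maps $c,h,\Delta,\beta$ take place away from $\partial_0$, so they commute with all of this structure.

We use two earlier results. The first is the rational form of secondary stability.

\begin{theorem}[{\cite[Theorems A and B]{GKRW}}]\label{thm:GKRW}
We have $H_{g,d}(R/(\sigma,\lambda))=0$ for $5d<4g$. Every power of $\lambda$ is nonzero in $H_{*,*}(R/\sigma)$.
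\end{theorem}

The second concerns the ordered arc complex. Fix points on two different boundary components of $\Sigma_{g,b}$. A $p$-simplex is an isotopy class of $p+1$ arcs joining these points which have disjoint interiors, have connected complement, and occur in opposite orders at the two endpoints.

\begin{theorem}[{\cite{RW16}, \cite[Section 2]{Wah}}]\label{thm:arcs}
The ordered arc complex is $(g-2)$-connected. The group $\Gamma_{g,b}$ acts transitively on its $p$-simplices, and the stabilizer is the mapping class group $\Gamma_{g-p,b+p-1}$ of the cut surface.
\end{theorem}

For $n\geq1$, put one endpoint on $\partial_n$ and the other on $\partial_0$, away from the interval used for left multiplication. Taking homotopy orbits gives an augmented semi-simplicial module $X_\bullet(n)\to F_n$, which we call the \emph{arc resolution}. By Theorem~\ref{thm:arcs}, the module $X_p(n)$ is $F_{n+p-1}$ with genus raised by $p$, and the cone $Y_n$ of $\Vert X_\bullet(n)\Vert\to F_n$ satisfies
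\begin{equation}\label{eq:Y}
H_{g,d}(Y_n)=0\quad\text{for } d<g.
\end{equation}

\begin{proposition}\label{prop:range}
For every $n\geq0$, the map $H_{g,d}(F_n/\sigma)\to K_{3d-2g}(F_n)$ is a surjection for $5d\leq4g+1$ and an isomorphism for $5d\leq 4g-4$. Moreover, $K_s(F_n)=0$ for $s<0$, and $K_0(R)=\Q$.
\end{proposition}

\begin{proof}
We show that $H_{g,d}(F_n/(\sigma,\lambda))=0$ for $5d<4g$ by induction on $2g+n$. We may assume $g,d\geq0$, and the case $n=0$ is Theorem~\ref{thm:GKRW}. For $n\geq1$, the $p$-simplices of the arc resolution contribute a subquotient of $H_{g-p,d-p}(F_{n+p-1}/(\sigma,\lambda))$, which vanishes by induction. Taking the cones of $\sigma$ and $\lambda$ involves shifts by $(1,1)$ and $(3,3)$, so $Y_n/(\sigma,\lambda)$ also satisfies \eqref{eq:Y}. This completes the induction.

The two ranges follow from the long exact sequence for $\lambda$. If $3d\leq 2g$ and $g>0$, the same sequence shows that every class in $H_{g,d}(F_n/\sigma)$ is divisible by $\lambda$. Hence these groups vanish in negative offset, and $K_0(R)$ is spanned by the unit. The unit is nonzero by Theorem~\ref{thm:GKRW}.
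\end{proof}

\subsection{A Homology Theory with a K\"unneth Theorem}
We now kill the homology of $K$ in positive offset. The result plays the role of a residue field, as Morava $K$-theory does in stable homotopy theory.

Suppose that $\lambda$ acts invertibly on a module $Y$. We write $H_s(Y)$ for its homology in offset $s$, and $Y[s]$ for its shift by any bidegree of offset $s$. The definition of $K$ gives an exact sequence
\begin{equation}\label{eq:maps}
H_{s+1}(Y)\to[K[s],Y]\to H_s(Y)\xrightarrow{\sigma}H_{s-2}(Y).
\end{equation}
By Proposition~\ref{prop:range}, it follows that $[K[-2],K]=0$. So $\sigma$ acts as zero on $K$, and $K\otimes K\simeq K\oplus K[1]$.

\begin{lemma}\label{lem:L}
There is a map of modules $K\to L$ with the following properties.
\begin{enumerate}
\item It is an isomorphism on $H_0$, and $H_s(L)=0$ for $s\neq0$.
\item Its cone has an exhaustive filtration whose quotients are sums of modules $K[s]$ with $s\geq4$.
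\item There is a product $L\otimes L\to L$ which is unital and associative up to homotopy.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $L^0:=K$. Suppose that $L^{s-1}$ has been constructed and that its only homology in offsets less than $s$ is $H_0=\Q$. We claim that $\sigma$ kills $H_s(L^{s-1})$. For $s\neq2$ the target of $\sigma$ is zero. For $s=2$ every class comes from $H_2(K)$, because $L^1/K$ is a sum of copies of $K[4]$.

By \eqref{eq:maps}, there is a map $\bigoplus K[s]\to L^{s-1}$ which is surjective on $H_s$. Let $L^s$ be its cone. Then $H_s(L^s)=0$, the lower homology is unchanged, and $L^s/L^{s-1}=\bigoplus K[s+3]$. The colimit $L$ satisfies (1) and (2).

By \eqref{eq:maps}, we have $[K,L]=\Q$ and $[K[s],L]=0$ for $s\geq1$. The module $K^{\otimes r}$ is the sum of $K$ and of modules $K[s]$ with $s\geq1$. By (2), the module $L^{\otimes r}$ is obtained from it by successively coning off maps from sums of modules $K[s]$ with $s\geq1$. Obstruction theory shows that there is a unique homotopy class of maps $L^{\otimes r}\to L$ sending $1\otimes\cdots\otimes1$ to $1$. The cases $r=1,2,3$ give (3).
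\end{proof}

\begin{definition}
For a module $M$, let $L_s(M):=H_s(L\otimes M)$.
\end{definition}

\begin{lemma}\label{lem:hurewicz}
If $K_s(M)=0$ for $s<t$, then $L_s(M)=0$ for $s<t$ and $K_t(M)\to L_t(M)$ is an isomorphism. Consequently, if $M$ is bounded below and $L_s(M)=0$ for $s\leq t$, then $K_s(M)=0$ for $s\leq t$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:L}(2), the homology of $(L/K)\otimes M$ lies in offsets at least $t+4$. Connecting maps lower offset by $3$, which gives the first claim. For the second, apply the first to the lowest nonzero group $K_s(M)$.
\end{proof}

\begin{lemma}\label{lem:kunneth}
For every module $M$, the product on $L$ and the equivalence $F_n\otimes L\simeq L\otimes F_n$ induce an isomorphism
\[
L_*(F_n)\otimes_\Q L_*(M)\to L_*(F_n\otimes M).
\]
\end{lemma}

\begin{proof}
Both sides are homology theories in $M$ which preserve direct sums. The map is an isomorphism for all shifts of $R$, and these generate the category of modules.
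\end{proof}

\section{Adding a Boundary Component}\label{sec:boundary}

In this section, we compute $L_*(F_n)$. Let $\A:=L_*(F_1)$, and let $\iota\in\A_0$ be the class of the annulus.

\begin{proposition}\label{prop:tensor}
The product $\A^{\otimes n}\to L_*(F_n)$ is an isomorphism.
\end{proposition}

\begin{proof}
Let $C(m,n)$ be the cone of $F_m\otimes F_n\to F_{m+n}$. By Lemma~\ref{lem:kunneth}, it is enough to show that $L_*(C(m,n))=0$. This is clear for $n=0$. It holds in negative offsets by Proposition~\ref{prop:range} and Lemmas~\ref{lem:hurewicz} and~\ref{lem:kunneth}.

Suppose that $n\geq1$. Boundary connected sum gives a map $F_m\otimes X_\bullet(n)\to X_\bullet(m+n)$ of arc resolutions. On $p$-simplices, it is the product $F_m\otimes F_{n+p-1}\to F_{m+n+p-1}$ with genus raised by $p$. By \eqref{eq:Y}, the class $\lambda$ acts locally nilpotently on the homology of each $Y_n$. Hence $L_*$ vanishes on $Y_{m+n}$ and on $F_m\otimes Y_n$.

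The bidegree $(p,p)$ has offset $p$, so $L_s(C(m,n))$ has a filtration by subquotients of the groups $L_{s-p}(C(m,n+p-1))$ for $p\geq0$. These vanish by induction on $s$ and, for fixed $s$, on $n$.
\end{proof}

We need two calculations in low genus. Recall that $H_1(\Gamma_{2,b};\Z)=\Z/10$ for all $b\geq0$, generated by a nonseparating Dehn twist \cite{Kor}. In this group, a boundary twist is zero, and a twist around a one-holed torus is $12$ times the generator. Recall also that the Hodge class has order exactly $10$ in $H^2(\Gamma_2;\Z)$ \cite{Mum}.

\begin{lemma}\label{lem:low}
\leavevmode
\begin{enumerate}
\item We have $\A_s=0$ for $s<0$, $\A_0=\Q\iota$, and $\A_1=0$.
\item There is a class $\nu\in\A_2$ with $h(\nu)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\iota\colon R\to F_1$ has the retraction $c$. By Lemma~\ref{lem:hurewicz}, Part (1) follows if $\iota$ is surjective on $K_0$ and $K_1$. By Proposition~\ref{prop:range}, we may check this modulo $\sigma$ in bidegrees $(0,0)$ and $(1,1)$. The first case is clear. In the second, $H_{1,1}(F_1/\sigma)$ is the quotient of $H_1(\Gamma_{1,2})$ by the twist $T$ around $\partial_1$. The kernel of $c\colon\Gamma_{1,2}\to\Gamma_{1,1}$ is the fundamental group of the unit tangent bundle of $\Sigma_{1,1}$, and $T$ is the class of the fiber. Since the coinvariants of $H_1(\Sigma_{1,1})$ vanish, $H_1(\Gamma_{1,2})$ is spanned by $T$ and $H_1(\Gamma_{1,1})$, as required.

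For Part (2), the twist $T$ vanishes in $H_1(\Gamma_{2,2};\Z)$, so it is the boundary of a class $\nu\in H_2(\Gamma_{2,2},\Gamma_{1,2};\Z)$. The boundary of $h(\nu)\in H_2(\Gamma_{3,1},\Gamma_{2,1};\Z)$ is a twist around a one-holed torus, which is nonzero in $\Z/10$.

Choose an integral cocycle $z$ for the Hodge class on $\Gamma_{3,1}$. Its restriction to $\Gamma_{2,1}$ is the coboundary of a rational cochain $\phi$, and $\phi$ modulo $\Z$ is a faithful character of $\Z/10$. The relative cocycle $(z,\phi)$ therefore takes a nonintegral value on $h(\nu)$. So $h(\nu)$ is nonzero in $H_{3,2}(R/\sigma)=\Q\lambda$. We take the image of $\nu$ in $\A_2$ and rescale it.
\end{proof}

\begin{theorem}\label{thm:ranktwo}
The classes $\iota$ and $\nu$ are a basis of $\A$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:tensor}, the gluing maps induce linear maps $c,h\colon\A\to\Q$, $\Delta\colon\A\to\A\otimes\A$, and $\beta\colon\A\otimes\A\to\Q$. Gluing diffeomorphic surfaces gives homotopic maps, so
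\[
(c\otimes1)\Delta=1=(1\otimes c)\Delta,\qquad h=\beta\Delta,\qquad(1\otimes\beta)(\Delta\otimes1)=(\beta\otimes1)(1\otimes\Delta).
\]
Both sides of the last equation attach a pair of pants along two of its boundary circles.

The first equation and Lemma~\ref{lem:low}(1) give $\Delta\nu=\nu\otimes\iota+\iota\otimes\nu$. Hence $\beta(\nu\otimes\iota)+\beta(\iota\otimes\nu)=1$. Suppose that $\beta(\iota\otimes\nu)\neq0$; the other case follows by reversing the order of all tensor factors.

For any $z\in\A$, the class $\Delta z$ is $z\otimes\iota$ plus terms whose second factor has positive offset. The map $\beta$ vanishes outside offset $2$. Applying the last equation to $z\otimes\nu$ therefore gives
\[
\beta(\iota\otimes\nu)\,z=\beta(z\otimes\nu)\,\iota+\beta(z\otimes\iota)\,\nu.
\]
So $\iota$ and $\nu$ span $\A$. They are nonzero and have different offsets.
\end{proof}

\begin{corollary}\label{cor:double}
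\leavevmode
\begin{enumerate}
\item As a graded representation of the symmetric group, $L_*(F_n)$ is $\A^{\otimes n}$ with the action permuting the factors. It is concentrated in even offsets.
\item Closing the last boundary component gives an isomorphism
\[
(c,h)\colon K_s(F_{n+1})\to K_s(F_n)\oplus K_{s-2}(F_n).
\]
\end{enumerate}
\end{corollary}

\begin{proof}
The functionals $c$ and $h$ are the basis dual to $\iota$ and $\nu$. So the $2^n$ ways of applying $c$ or $h$ at each of $\partial_1,\ldots,\partial_n$ form a basis of the dual of $L_*(F_n)$. The symmetric group permutes this basis, which proves (1). It also follows that $(c,h)$ is an isomorphism on $L_*$. Its cone is bounded below, so Lemma~\ref{lem:hurewicz} gives (2).
\end{proof}

\section{Configuration Spaces and the Universal Jacobian}\label{sec:jacobian}

In this section, we prove Theorem~\ref{thm:open}. We place $H=H_1(\Sigma_{g,1})$ in degree $1$ and use the Koszul sign rule throughout.

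\begin{definition}
Let $J^n:=\bigoplus_gC_*(\Gamma_{g,1};\Lambda^nH)$, where $\Lambda^nH$ lies in degree $n$. Boundary connected sum makes $J:=\bigoplus_nJ^n$ an algebra with $J^0=R$. Let $\tau\in H_0(\Gamma_{1,1};\Lambda^2H)$ be the orientation class.
\end{definition}

More generally, let $V$ be a functor to chain complexes from the topological category of surfaces $\Sigma_{g,1}$ and embeddings which preserve a marked interval in the boundary. The homotopy orbits $\bigoplus_gV(\Sigma_{g,1})_{h\Diff_\partial}$ form a module, and this construction is exact in $V$. Two natural equivalences will be used.
\begin{itemize}
\item A point of the marked interval gives a splitting $C_*(\Sigma_{g,1})\simeq\Q\oplus H$.
\item For oriented manifolds, Poincar\'e duality identifies chains with compactly supported cochains, naturally for open embeddings.
\end{itemize}

\subsection{The Stratification by Configuration Spaces}

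\begin{definition}
Let $\V$ be the set of triples $v=(i,j,\varepsilon)$ with $i\geq0$, $j\geq1$, $\varepsilon\in\{0,1\}$, and $(i,j)\neq(0,1)$. The \textbf{weight} of $v$ is the positive integer
\[
|v|:=2(3i+2j+\varepsilon-3).
\]
The weight $|\alpha|$ of a commutative monomial $\alpha$ in the elements of $\V$ is the sum of the weights of its factors.
\end{definition}

\begin{proposition}\label{prop:count}
The module $J^n$ is bounded below, and $\dim L_{2n+s}(J^n)$ is at most the number of monomials in $\V$ of weight $s$. In particular, $K_{2n}(J^n)\to L_{2n}(J^n)$ is an isomorphism.
\end{proposition}

\begin{proof}
Let $S^n$ be the module associated to the chains on the $n$-th symmetric product of the interior of the surface. Since we work rationally, these chains are $\Sym^n(\Q\oplus H)$. Hence
\begin{equation}\label{eq:split}
S^n\simeq J^0\oplus J^1\oplus\cdots\oplus J^n.
\end{equation}

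The symmetric product is an oriented $2n$-manifold. The divisors with $m_j$ points of multiplicity $j$, for each $j$, form a stratum. This stratum is an unordered configuration space of $m=\sum m_j$ points colored by their multiplicities, and it is an oriented $2m$-manifold. Filter compactly supported cochains by $m$ and apply Poincar\'e duality. This gives a finite filtration of $S^n$ whose quotients are sums of the modules associated to the strata, each suspended $2(n-m)$ times.

Configurations of $m$ ordered framed points give the module $F_m$. So the module associated to a stratum is the homotopy orbits of $F_m$ under $SO(2)^m\rtimes\prod_j\mathfrak S_{m_j}$. It is bounded below, and therefore so are $S^n$ and $J^n$. By Corollary~\ref{cor:double}(1), the homotopy orbit spectral sequence for $L_*$ of this module starts from
\[
\bigotimes_j\Sym^{m_j}\big(\A\otimes H_*(BSO(2))\big).
\]
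This lies in even offsets, and differentials change offset by $3$. So this spectral sequence collapses, and so does the spectral sequence of the stratification. We obtain
\[
\sum_{n,s}\dim L_s(S^n)\,z^nT^s=\prod_{i\geq0,\ j\geq1,\ \varepsilon\in\{0,1\}}\big(1-z^jT^{6i+6(j-1)+2\varepsilon}\big)^{-1}.
\]
By \eqref{eq:split}, passing from $S^n$ to $J^n$ removes the factor $(1-z)^{-1}$ indexed by $(0,1,0)$. Replacing $z$ by $zT^{-2}$ then gives
\[
\sum_{n,s}\dim L_{2n+s}(J^n)\,z^nT^s=(1-z)^{-1}\prod_{v=(i,j,\varepsilon)\in\V}\big(1-z^jT^{|v|}\big)^{-1}.
\]
This proves the bound. The last claim follows from Lemma~\ref{lem:hurewicz}.
\end{proof}

\subsection{Inverting the Orientation Class}
Let $\pi\colon C\to B\Gamma_{g,1}$ be the universal surface bundle with its boundary closed by a disk. Let $o\in H^2(C)$ be dual to the section given by the center of this disk, and let $e:=e(T_\pi)-2o$. Let $\omega\in H^1(C;H)$ be the unique class which vanishes on the section and restricts to the identity of $H$ on each fiber. Then
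\[
o^2=oe=o\omega=0,\qquad\pi_*e=-2g.
\]
For a suitable sign of the intersection form $\langle-,-\rangle$ on $H$, we have Morita's contraction formula \cite{Mor89}:
\begin{equation}\label{eq:contract}
\langle\omega_1,\omega_2\rangle=[\mathrm{diag}]-o_1-o_2,\qquad\langle\omega,\omega\rangle=e.
\end{equation}
The first equation takes place on the fiber product of two copies of $C$. It holds because the two sides agree on each fiber and vanish when either point lies on the section. The second equation is its restriction to the diagonal.

Let $I$ be the set of pairs $(i,j)$ of nonnegative integers with $i+j\geq2$, and set
\[
m_{ij}:=\pi_*(e^i\omega^j)\in H^{2i+j-2}(\Gamma_{g,1};\Lambda^jH).
\]
These classes are additive under boundary connected sum. The following is the twisted form of the Madsen--Weiss theorem.

\begin{theorem}[{\cite{Iva,Kaw,MW}; see also \cite{Loo,CM}}]\label{thm:twisted}
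For fixed $d$ and $j$, the restriction map $H^d(\Gamma_{g+1,1};\Lambda^jH)\to H^d(\Gamma_{g,1};\Lambda^jH)$ is an isomorphism for large $g$. The sum of the stable groups is the polynomial ring on the classes $m_{ij}$ with $(i,j)\in I$.
\end{theorem}

\begin{definition}
Introduce variables $w_{ij}$ of weight $2(3i+j-3)$ for $(i,j)\in I$, and set
\[
W(x,y):=\sum_Iw_{ij}\,y^ix^j,\qquad E:=\exp\big(\pi_*W(\omega,e)\big)=\exp\Big(\sum_Iw_{ij}m_{ij}\Big).
\]
For $\xi\in H_d(\Gamma_{g,1};\Lambda^nH)$, let $E(\xi)$ be the evaluation of $E$ on $\xi$, using the wedge product followed by the projection $\Lambda^*H\to\Lambda^{2g}H=\Q$. Define
\[
\Theta\colon H_{*,*}(J)\to\Q[\tau,w_{ij}],\qquad\Theta(\xi):=\tau^gE(\xi).
\]
\end{definition}

A monomial in the $w_{ij}$ can occur in $E(\xi)$ only if $\sum(2i+j-2)=d$ and $\sum j=2g-n$. So $\Theta(\xi)$ is a polynomial, and its weight is $3d+n-2g$. This is the offset of $\xi$ minus $2n$. The only variables $w_{ij}$ of nonpositive weight are $w_{02}$, of weight $-2$, and $w_{03}$, of weight $0$.

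\begin{lemma}\label{lem:theta}
The map $\Theta$ induces a ring isomorphism $H_{*,*}(J)[\tau^{-1}]\cong\Q[\tau^{\pm1},w_{ij}]$. We have $\Theta(\sigma)=\pm2\tau w_{02}$. After rescaling $\lambda$, we have $\Theta(\lambda)\equiv\tau^3w_{03}^2$ modulo $w_{02}$.
\end{lemma}

\begin{proof}
Since the $m_{ij}$ are additive, $\Theta$ is multiplicative, and it sends $\tau$ to $\tau$. The wedge product identifies $H_d(\Gamma_{g,1};\Lambda^{2g-j}H)$ with the dual of $H^d(\Gamma_{g,1};\Lambda^jH)$. Under this identification, multiplication by $\tau$ is dual to restriction. The first claim now follows from Theorem~\ref{thm:twisted}. The second holds because $m_{02}$ is $\pm2$ times the orientation class in genus one.

By the degree constraints above, $\Theta(\lambda)\equiv\frac12m_{03}^2(\lambda)\,\tau^3w_{03}^2$ modulo $w_{02}$. The class $m_{03}^2$ is the fiber integral of $\omega_1^3\omega_2^3$. In genus three, the isomorphism $\Lambda^6H\cong\Q$ is the Pfaffian of the intersection form, a sum over $15$ pairings. Six of these give $\langle\omega_1,\omega_2\rangle^3$, and nine give $\langle\omega_1,\omega_1\rangle\langle\omega_1,\omega_2\rangle\langle\omega_2,\omega_2\rangle$. By \eqref{eq:contract}, both products equal $[\mathrm{diag}]\,e^2$. Hence $m_{03}^2=\pm15\kappa_1$, which is nonzero on $\lambda$.
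\end{proof}

Let $N:=\Q[w_{ij}:3i+j>3]$ be the polynomial ring on the variables of positive weight, and let $N_s$ be its part of weight $s$.

\begin{corollary}\label{cor:N}
Applying $\Theta$ and setting $\tau=w_{03}=1$ and $w_{02}=0$ defines maps $\bar\Theta\colon K_{2n+s}(J^n)\to N_s$. They induce an isomorphism from the colimit of
\[
K_s(J^0)\xrightarrow{\tau}K_{4+s}(J^2)\xrightarrow{\tau}K_{8+s}(J^4)\xrightarrow{\tau}\cdots
\]
to $N_s$. Every element of $N_s$ is the image of a class in $H_{*,*}(J^n)$ for all large even $n$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:theta}, $\sigma$ is not a zero divisor in $H_{*,*}(J)[\tau^{-1}]$. So the homology of $(J/\sigma)[\tau^{-1},\lambda^{-1}]$ is the quotient of $H_{*,*}(J)[\tau^{-1},\lambda^{-1}]$ by $\sigma$, which is $N[\tau^{\pm1},w_{03}^{\pm1}]$. Multiplication by $\tau^aw_{03}^b$ changes $n$ by $2a-3b$. Thus every monomial of $N$ has a multiple of this form with any prescribed value of $n$, and this multiple is unique up to a power of $\lambda$. The claims follow.
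\end{proof}

\subsection{Differential Operators}

\begin{definition}
For $v=(i,j,\varepsilon)\in\V$, consider the composition
\[
H^{\otimes j}\to C_*(\Sigma_{g,1})^{\otimes j}\to C_*(\Sigma_{g,1})\to C_*(\Sigma_{g,1})\to\Lambda^\varepsilon H.
\]
The outer maps come from the splitting $C_*(\Sigma_{g,1})\simeq\Q\oplus H$. The second map is the intersection product, that is, the cup product of compactly supported cochains. The third is the cap product with the $i$-th power of the Euler class. Let
\[
D_v\colon J^n\to J^{n-j+\varepsilon}
\]
be the map which extracts $j$ factors from $\Lambda^nH$ in all possible ways, applies this composition to them, and multiplies the result with the remaining factors.
\end{definition}

Each step is natural for embeddings, so $D_v$ is a map of modules. It preserves genus and lowers degree by $2i+2j-2$, so it lowers weight by $|v|$. Fix an order on $\V$. For a monomial $\alpha$, let $D_\alpha$ be the corresponding ordered product of the maps $D_v$.

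\begin{proposition}\label{prop:operators}
Under $\bar\Theta$, each $D_v$ acts on $N$ by a derivation. For each $s$, the functionals $D_\alpha\colon N_s\to N_0=\Q$ with $|\alpha|=s$ are linearly independent.
\end{proposition}

\begin{proof}
Let $\delta$ be the operator on $H^*(C;\Lambda^*H)$ which multiplies by $\omega$ and contracts its coefficient into $\Lambda^*H$ using the intersection form. It is an even derivation, it is linear over $H^*(C)$, and $o\delta=0$. The inclusion and the projection of the summand $H$ of $C_*(\Sigma_{g,1})$ are both represented by $\omega$, the former through Poincar\'e duality. So, up to a constant sign, $D_v$ is the cap product with $\pi_*(e^i\omega^\varepsilon\delta^j)$. Contractions have no component in $\Lambda^{2g}H$, so integration by parts gives
\[
E(D_v\xi)=\pm\,\pi_*\big(e^i\delta^j(\omega^\varepsilon E)\big)(\xi).
\]

By \eqref{eq:contract} and the fact that $W_x(0,0)=0$, we have
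\[
\delta\omega=e,\qquad\delta E=\big(W_x(\omega,e)-o\,\pi^*\pi_*W_x(\omega,e)\big)E.
\]
Since $(i,j)\neq(0,1)$, the term containing $o$ is always killed by another factor of $e$ or $\delta$. Therefore
\[
\pi_*\big(e^i\delta^j(\omega^\varepsilon E)\big)=\pi_*\big(f_v(\omega,e)\big)E,\qquad\text{where } f_v:=y^i(y\partial_x+W_x)^jx^\varepsilon.
\]
Now $\pi_*(e^k\omega^l)E$ equals $\partial E/\partial w_{kl}$ for $(k,l)\in I$, equals $-2gE$ for $(k,l)=(1,0)$, and vanishes otherwise. Write $f_v=\sum f_{kl}y^kx^l$. Up to sign, $\Theta$ carries $D_v$ to the derivation
\[
\sum_If_{kl}\frac{\partial}{\partial w_{kl}}-2f_{10}\,\tau\frac{\partial}{\partial\tau}.
\]
This derivation lowers weight, so it sends $\tau$, $w_{03}$, and $w_{02}$ into the ideal $(w_{02})$. Hence it descends to $N$.

The value of this vector field at the origin of $N$ is found by setting $W=x^3$, and then
\[
f_v=3^jy^ix^{2j+\varepsilon}+(\text{a multiple of }y^{i+1}).
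\]
The monomials $y^ix^{2j+\varepsilon}$ are distinct and correspond to generators of $N$. So the tangent vectors at the origin defined by the $D_v$ are linearly independent.

Let $\mathfrak m\subset N$ be the ideal of the origin. If $\alpha$ has $r$ factors, then the constant term of $D_\alpha$ kills $\mathfrak m^{r+1}$. On $\mathfrak m^r/\mathfrak m^{r+1}$, it is the symmetric product of the corresponding tangent vectors. These symmetric products are linearly independent, which proves the proposition.
\end{proof}

We now prove Theorem~\ref{thm:open}.

\begin{proof}[Proof of Theorem~\ref{thm:open}]
Fix $t\geq0$. By Proposition~\ref{prop:operators} and Corollary~\ref{cor:N}, there is an even $n$ and there are classes $\xi_\alpha\in H_{*,*}(J^n)$ of offset $2n+|\alpha|$, one for each monomial of weight at most $t$, with the following property. When $|\alpha'|=|\alpha|$, the number $\bar\Theta(D_{\alpha'}\xi_\alpha)$ is $1$ if $\alpha'=\alpha$ and is $0$ otherwise. These classes define a map from a sum of shifts of $R$,
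\[
\Psi\colon\bigoplus_{|\alpha|\leq t}R\cdot\xi_\alpha\to J^n.
\]

Let $s\leq t$. We claim that the classes $\xi_\alpha$ with $|\alpha|=s$ are linearly independent in $L_{2n+s}(J^n)$. Indeed, if $|\alpha'|=s$, then the map of modules $D_{\alpha'}$ sends this group to $L_{2n'}(J^{n'})$ for some $n'$. By Proposition~\ref{prop:count}, the latter group equals $K_{2n'}(J^{n'})$, so we may apply $\bar\Theta$. The resulting functionals are dual to the $\xi_\alpha$, which proves the claim.

By the bound in Proposition~\ref{prop:count}, these classes are a basis. So $L_*$ of the cone of $\Psi$ vanishes in offsets at most $2n+t$. By Lemma~\ref{lem:hurewicz}, the same is true for $K_*$. Therefore
\[
\bigoplus_\alpha K_{s-|\alpha|}(R)\cong K_{2n+s}(J^n)\qquad\text{for } s\leq t-3.
\]
The same argument applies to the classes $\xi_\alpha\tau^l$ for every $l\geq0$. Passing to the colimit, Corollary~\ref{cor:N} identifies the left-hand side with $N_s$. Since $t$ was arbitrary,
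\[
\Big(\sum_s\dim K_s(R)\,T^s\Big)\prod_{v\in\V}\big(1-T^{|v|}\big)^{-1}=\prod_{3i+l>3}\big(1-T^{2(3i+l-3)}\big)^{-1}.
\]
Setting $l=2j+\varepsilon$ matches the factors indexed by $\V$ with the factors on the right which have $l\geq2$. In the remaining factors $l$ is $0$ or $1$, and $3i+l-3$ runs once through the positive integers not congruent to $2$ modulo $3$. So $\sum_s\dim K_s(R)\,T^s=\sum_mq(m)T^{2m}$. The second statement of the theorem follows from Proposition~\ref{prop:range}.
\end{proof}

\section{Linear Independence of the Faber--Zagier Relations}\label{sec:FZ}

In this section, we give a lower bound for the number of relations among the classes $\kappa_i$. Consider the series
\[
A:=\sum_{i\geq0}\frac{(6i)!}{(3i)!\,(2i)!}\,t^i,\qquad B:=\sum_{i\geq0}\frac{(6i)!}{(3i)!\,(2i)!}\,\frac{6i+1}{6i-1}\,t^i.
\]
Let $\bp=(p_1,p_3,p_4,p_6,\ldots)$ be variables indexed by the positive integers not congruent to $2$ modulo $3$. Define $c_r\in\Q[[\bp]]$ by
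\[
\sum_{r\geq0}c_rt^r=\log\big((1+tp_3+t^2p_6+\cdots)A+(p_1+tp_4+t^2p_7+\cdots)B\big).
\]

\begin{definition}\label{def:FZ}
For a partition $\mu$ with no part congruent to $2$ modulo $3$, let $FZ(g,k,\mu)$ be the coefficient of $t^k\bp^\mu$ in $\exp(-\sum_{r\geq0}c_r\kappa_rt^r)$, where $\kappa_0=2g-2$. Set $n:=3k-g-1$. The \textbf{Faber--Zagier relations} of codimension $k$ are the $a(n)$ polynomials $FZ(g,k,\mu)$ with $|\mu|\leq n$ and $|\mu|\equiv n\pmod2$.
\end{definition}

\begin{theorem}[\cite{PP}]\label{thm:PP}
The Faber--Zagier relations vanish in the rational Chow ring of $\M_g$, and hence in its cohomology.
\end{theorem}

Since $c_1(0)=60$, we can define $y_r:=c_r/c_1^r\in\Q[[\bp]]$ for $r\geq1$.

\begin{lemma}\label{lem:riccati}
Let $j\geq1$, and let $v=\sum_{i\leq j}v_i\,\partial/\partial p_i$ be a tangent vector at $\bp=0$. If $v(y_r)=0$ for $1\leq r\leq2j$, then $v=0$.
\end{lemma}

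\begin{proof}
Let $\theta:=t\,d/dt$ and $U:=1+6\theta\log A$. Comparing coefficients gives $A+B=144t(6\theta+1)A$ and $\theta A=12t(6\theta+5)(6\theta+1)A$. Equivalently,
\begin{equation}\label{eq:riccati}
B/A=144tU-1,\qquad U-1=72t\,(6\theta U+U^2+4U).
\end{equation}

Put $\gamma:=v(c_1)/c_1(0)$. The hypothesis says that $v(c_r)=\gamma rc_r(0)$ for $1\leq r\leq2j$. That is,
\[
\sum_iv_{3i}t^i+\sum_iv_{3i+1}t^i(144tU-1)-\frac\gamma6(U-1)
\]
is constant modulo $t^{2j+1}$. After subtracting this constant, we can write the condition as $fU\equiv u\pmod{t^{2j+1}}$, where
\[
f=-\frac\gamma6+144\sum_iv_{3i+1}t^{i+1}
\]
has degree at most $(j+2)/3$ and $u$ is a polynomial of degree at most $j/3$. If $f=0$, then $u=0$, and it follows that $v=0$.

Suppose that $f\neq0$. The expression
\[
fu-f^2-72t\big(6(f\theta u-u\theta f)+u^2+4fu\big)
\]
is a polynomial of degree at most $2j$. By \eqref{eq:riccati}, it becomes zero when $u$ is replaced by $fU$. So it is divisible by $t^{2j+1}$, and hence it is zero. Thus $u/f$ solves the differential equation in \eqref{eq:riccati}, and it is a power series because $fU\equiv u$. That equation has a unique power series solution, so $U=u/f$. This is impossible, since $A$ has radius of convergence zero.
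\end{proof}

\begin{proposition}\label{prop:independent}
If $k\geq2n$, then the polynomials $FZ(g,k,\mu)$ with $|\mu|\leq n$ are linearly independent in $\Q[\kappa_1,\kappa_2,\ldots]$.
\end{proposition}

\begin{proof}
Give $p_i$ degree $i$, and let $I_{>n}\subset\Q[[\bp]]$ be the ideal of series with no terms of degree at most $n$. Let $V_k$ be the span of the products $y_{r_1}\cdots y_{r_l}$ with $\sum r_i=k$. Then $V_kV_{k'}\subset V_{k+k'}$, and $V_k\subset V_{k+1}$ because $y_1=1$.

We claim that for every variable $p_j$ there is an element $p_j'\in V_{2j}$ with $p_j'\equiv p_j$ modulo $I_{>j}$. By Lemma~\ref{lem:riccati}, some linear combination of $y_1,\ldots,y_{2j}$ is congruent modulo $I_{>j}$ to $p_j$ plus decomposable monomials. We remove these monomials in order of increasing degree by subtracting products of the $p_i'$ with $i<j$. These products lie in $V_{2j}$ and have no linear terms. The claim follows by induction.

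Taking products of the $p_j'$ shows that $V_k\to\Q[[\bp]]/I_{>n}$ is surjective for $k\geq2n$. A linear relation among the $FZ(g,k,\mu)$ defines a functional $\phi$ on this quotient. Extracting the coefficient of $\kappa_{r_1}\cdots\kappa_{r_l}$ in the relation shows that $\phi$ kills $\exp(-(2g-2)c_0)\,c_{r_1}\cdots c_{r_l}$ whenever $\sum r_i=k$. So $\phi$ kills the product of $V_k$ with the unit $\exp(-(2g-2)c_0)\,c_1^k$. Therefore $\phi=0$.
\end{proof}

\section{Closing the Last Boundary Component}\label{sec:closed}

In this section, we deduce the results for closed surfaces. As in \cite{Him}, we resolve a closed manifold by open ones. The version we need is Randal-Williams' resolution by disks (\cite{RW16}; see also \cite[Section 5]{Wah}). For a connected surface, the semi-simplicial space whose $p$-simplices are $p+1$ disjoint embedded disks in the interior has weakly contractible realization. Taking homotopy orbits gives a weak equivalence
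\begin{equation}\label{eq:disks}
\big\Vert[p]\mapsto B\Gamma_{g,b+p+1}\big\Vert\simeq B\Gamma_{g,b}\qquad(g\geq2,\ b\geq0),
\end{equation}
which is natural for inclusions of surfaces.

\begin{definition}
Let $P_{g,b}$ be the homotopy pushout of
\[
B\Gamma_{g,b}\xleftarrow{\ c\ }B\Gamma_{g,b+1}\xrightarrow{\ h\ }B\Gamma_{g+1,b},
\]
where both maps close the last boundary component. In particular, $P_{g,0}=P_g$.
\end{definition}

The Pontryagin--Thom construction is compatible with gluing cobordisms \cite{GMTW}. It therefore gives maps $P_{g,b}\to\Omega$ which are compatible with closing boundary components by disks and, for $b\geq1$, with stabilization at $\partial_0$.

\begin{proposition}\label{prop:pushout}
If $g\geq2$, $b\geq0$, and $5d\leq4g$, then $H_d(\Omega,P_{g,b})=0$.
\end{proposition}

\begin{proof}
Suppose first that $b\geq1$. For $g'>g$ and $d'\leq d$ we have $5d'\leq4g'-4$. By Proposition~\ref{prop:range} and Corollary~\ref{cor:double}(2), the map
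\[
(c,h)\colon H_{g',d'}(F_b/\sigma)\to H_{g',d'}(F_{b-1}/\sigma)\oplus H_{g'+1,d'}(F_{b-1}/\sigma)
\]
is an isomorphism. The Mayer--Vietoris sequence gives $H_d(P_{g',b},P_{g'-1,b})=0$ for all $g'>g$. As $g'\to\infty$, each of the three spaces defining $P_{g',b}$ acquires the homology of $\Omega$, and hence so does $P_{g',b}$. This proves the case $b\geq1$.

Applying \eqref{eq:disks} to the three spaces defining $P_g$ gives $P_g\simeq\Vert[p]\mapsto P_{g,p+1}\Vert$ over $\Omega$. So there is a spectral sequence
\[
E^1_{p,t}=H_t(\Omega,P_{g,p+1})\Longrightarrow H_{p+t}(\Omega,P_g),
\]
and the case $b=0$ follows.
\end{proof}

We now prove the remaining theorems.

\begin{proof}[Proof of Theorems~\ref{thm:closed} and~\ref{thm:taut}]
Theorem~\ref{thm:closed}(1) is the case $b=0$ of Proposition~\ref{prop:pushout}. For $5d\leq4g$, it implies that the Mayer--Vietoris map
\begin{equation}\label{eq:MV}
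H^d(\Omega,B\Gamma_g)\oplus H^d(\Omega,B\Gamma_{g+1})\to H^d(\Omega,B\Gamma_{g,1})
\end{equation}
is injective. The dimension of the target is at most $\sum_{g'>g}\dim H_d(\Gamma_{g',1},\Gamma_{g'-1,1})$, and Theorem~\ref{thm:open} applies to every term of this sum. If $d$ is odd, it follows that all the groups in \eqref{eq:MV} vanish.

Suppose that $d=2k$, and let $n=3k-g-1$. The target of \eqref{eq:MV} has dimension at most
\[
\sum_{m\leq n}q(m)=a(n)+a(n-1).
\]
On the other hand, $5k\leq2g$ implies $k\geq2n$. By Theorem~\ref{thm:PP} and Proposition~\ref{prop:independent}, the image of $H^{2k}(\Omega,B\Gamma_g)$ in $H^{2k}(\Omega)$ contains $a(n)$ linearly independent Faber--Zagier relations. In the same way, $H^{2k}(\Omega,B\Gamma_{g+1})$ has dimension at least $a(n-1)$.

Since \eqref{eq:MV} is injective, all of these bounds are equalities. This proves Theorem~\ref{thm:closed}(2). It also shows that $H^{2k}(\Omega,B\Gamma_g)\to H^{2k}(\Omega)$ is injective and that the Faber--Zagier relations are a basis of its image. This is Theorem~\ref{thm:taut}(2) in cohomology. The statement for the Chow ring follows, because every relation there holds in cohomology and the Faber--Zagier relations hold there.

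Finally, suppose that $5(d+1)\leq4g$. We have shown that $H^{d+1}(\Omega,B\Gamma_g)\to H^{d+1}(\Omega)$ is injective, whatever the parity of $d$. So $H^d(\Omega)\to H^d(\M_g)$ is surjective, which is Theorem~\ref{thm:taut}(1).
\end{proof}

\begin{remark}
The slope $4/5$ in our theorems comes from Theorem~\ref{thm:GKRW} and Proposition~\ref{prop:independent}, and we make no claim that it is optimal. Rational coefficients are used in an essential way in Section~\ref{sec:jacobian}. We do not know the torsion in the integral secondary stable homology. We also do not know whether the groups $H_d(\Omega,B\Gamma_g;\mathbb F_p)$ are eventually constant along lines of slope $2/3$ or only periodic, as the results of \cite{Him} for configuration spaces might suggest.
\end{remark}

\end{document}
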